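# Cohen's isomorphism theorem for Fourier algebras, without amenability or complete boundedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** For arbitrary locally compact groups, every algebra isomorphism $A(G)\to A(H)$ is induced by a map that is affine or anti-affine on an open coset around each point. This describes all isomorphisms for compact, connected and almost connected groups. In particular, a connected group is determined by the abstract algebra $A(G)$. The corresponding global statement is false: we disprove Spronk's conjecture that bounded homomorphisms of Fourier algebras of amenable groups are mixed piecewise affine. We also show that all countable nonabelian free groups have isomorphic Fourier algebras.

## 1. Introduction

The Fourier algebra $A(G)$ of a locally compact group is a commutative semisimple Banach algebra with spectrum $G$ [Ey]. Hence every algebra isomorphism $\Phi:A(G)\to A(H)$ is bounded, has bounded inverse, and has the form $\Phi u=u\circ\alpha$ for a homeomorphism $\alpha:H\to G$. The problem is to decide which $\alpha$ occur.

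A map on a coset is *affine* if $\alpha(rs^{-1}t)=\alpha(r)\alpha(s)^{-1}\alpha(t)$, and *anti-affine* if $\alpha(rs^{-1}t)=\alpha(t)\alpha(s)^{-1}\alpha(r)$. A map is *piecewise affine* if its domain splits into finitely many sets of the open coset ring, on each of which it is the restriction of a continuous affine map. It is *mixed piecewise affine* if anti-affine pieces are also allowed.

### Previous results

The known structure theorems restrict either the groups or the map.

* Extending Beurling and Helson [BH], Cohen [Co] proved that for abelian groups all homomorphisms $A(G)\to B(H)$ come from piecewise affine maps. Host [Ho] proved this for $G$ virtually abelian and $H$ arbitrary.
* Walter [Wa] showed that isometric isomorphisms come from affine or anti-affine maps. Pham [Ph] described the contractive homomorphisms. Kuznetsova and Roydor [KR] obtained Walter's conclusion when $\|\Phi\|\|\Phi^{-1}\|<1+\varepsilon_0$ for a universal $\varepsilon_0>0$, or when $\|\Phi\|_{cb}<\sqrt{3/2}$.
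* Ilie and Spronk [IS] proved Cohen's theorem for *completely bounded* homomorphisms with $G$ *amenable*. Daws [Da] repaired a gap in the proof.

Spronk [Sp, Conjecture 4.8] proposed that, for amenable $G$, every bounded homomorphism comes from a mixed piecewise affine map. The general problem is recorded as open in [AEK].

### New results

**Theorem A.** *Let $G,H$ be any locally compact groups, and let $\Phi u=u\circ\alpha$ be an algebra isomorphism $A(G)\to A(H)$. Then every point of $H$ lies in an open coset on which $\alpha$ is affine or anti-affine.*

**Corollary.**

1. *If $A(G)\cong A(H)$ as algebras, then $G$ and $H$ have topologically isomorphic open subgroups.*
2. *If $H$ is connected, every algebra isomorphism $A(G)\to A(H)$ is isometric, and one exists if and only if $G\cong H$.*
3. *If $H$ is almost connected, for example compact, the algebra isomorphisms $A(G)\to A(H)$ are exactly the maps induced by mixed piecewise affine homeomorphisms.*

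For discrete groups Theorem A is empty, but its proof gives information on the large scale.

**Theorem B.** *Let $G,H$ be discrete and let $\Phi:A(G)\to A(H)$ be an algebra isomorphism. Then every amenable subgroup of $H$ has a finite-index subgroup that embeds in $G$. If $\Phi$ and $\Phi^{-1}$ are completely bounded, then $H$ itself has a finite-index subgroup that embeds in $G$.*

The next theorem shows that Theorem A cannot be made global, and that embedding in Theorem B cannot in general be improved to commensurability.

**Theorem C.**

1. *There are a two-generator solvable discrete group $G$ and an automorphism of $A(G)$, of norm at most $5$, that is not induced by a mixed piecewise affine map. So Spronk's conjecture is false.*
2. *The algebras $A(\mathbb F_n)$, $2\le n\le\infty$, are all completely isomorphic.*

We do not classify homomorphisms that are not isomorphisms. By Theorem C, no such classification can have the conjectured form.

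### Method

Cohen, Host and Ilie–Spronk show that the indicator of the graph of $\alpha$ is a Fourier–Stieltjes transform. This fails without complete boundedness. Instead we use an invariant mean to view the graph as a vector in a Hilbert space on which $H$ acts, and on which $G$ acts from both sides. The noncommutative Grothendieck inequality splits this vector into a part that is almost periodic relative to the left action of $G$ and a part that is almost periodic relative to the right action. These become the affine and anti-affine pieces.

The argument borrows ideas from the Furstenberg–Zimmer theory of compact extensions and from Popa's local quantization principle [Po]. Sections 2–5 prove a theorem about abstract groups. Section 6 deduces Theorems A and B. Section 7 proves Theorem C and is independent of the rest.

## 2. The main technical theorem

In Sections 2–5, $H$ and $G$ are discrete and possibly uncountable. Put $M=VN(H)$ and $N=VN(G)$, with canonical traces $\tau$. Thus $A(H)=L^1(M)$.

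Call an injection $\alpha:H\to G$ *Fourier-bounded* if the linear map $\alpha_*:\lambda_h\mapsto\lambda_{\alpha(h)}$ satisfies $\|\alpha_*x\|_1\le C\|x\|_1$ on $\mathbb C[H]$ for some $C$. Let $\mathfrak B$ be a left-invariant algebra of subsets of $H$ that contains all the sets
$$E(s,t,g,k)=\{b\in H:\alpha(sb)=g\,\alpha(tb)\,k\}\qquad(s,t\in H,\ g,k\in G).$$
An *ergodic mean* is an extreme point $m$ of the set of left-invariant finitely additive probabilities on $\mathfrak B$. For such $m$, the invariant vectors of $L^2(m)$ are the constants.

**Theorem 2.1.** *Let $\alpha$ be Fourier-bounded and let $m$ be an ergodic mean on $\mathfrak B$. Then there are a finite-index subgroup $H_*\le H$, finitely many injective homomorphisms $\rho_i:H_*\to G$ and finitely many injective anti-homomorphisms $\sigma_j:H_*\to G$ with the following property. For every finite $F\subset H_*$, the union of the sets*
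$$\{b:\alpha(hb)=\rho_i(h)\alpha(b)\ \ \forall h\in F\},\qquad\{b:\alpha(hb)=\alpha(b)\sigma_j(h)\ \ \forall h\in F\}$$
*has mean $1$.*

The proof uses two published results.

**(G)** (Pisier [Pi], Haagerup [Ha].) If $U$ is a bounded linear map from a C\*-algebra to a Hilbert space, then
$$\sum\|Ux_j\|^2\le\|U\|^2\Big(\Big\|\sum x_jx_j^*\Big\|+\Big\|\sum x_j^*x_j\Big\|\Big).$$

**(K)** (Kaniuth [Ka], Formanek [Fo].) Let $z$ be the central projection with $zM$ of type I and $(1-z)M$ of type II$_1$. Then either $z=0$, or $z=|Z|^{-1}\sum_{h\in Z}\lambda_h$ for a finite normal subgroup $Z$ with $H/Z$ virtually abelian.

If $z=0$ we set $|Z|=1$. By (K), $zM$ is a finite direct sum of matrix algebras over abelian algebras. So it is generated by its centre and a finite group $\mathcal U$ of unitaries.

### A Hilbert space

A *sheet* is a set $\{(b,g\alpha(sb)k):b\in B\}\subset H\times G$ with $B\in\mathfrak B$. Intersections and differences of sheets are sheets. So their indicators span a \*-algebra $\mathcal D$ of functions on $H\times G$. For $\xi\in\mathcal D$ put
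$$\int\xi=m\Big(\sum_g\xi(\cdot,g)\Big),\qquad\xi^\sharp(b)=\sum_g|\xi(b,g)|,\qquad[\xi]=\sup_b\xi^\sharp(b).$$
Passing to the Stone space of the ring generated by the sheets, we identify $\mathcal D$ with a dense algebra of simple functions in $\mathcal H=L^2(Y,\nu)$, for a measure space $(Y,\nu)$.

The group $H$ acts by left multiplication on the first coordinate. The group $G$ acts by left and by right multiplication on the second. These three actions commute and preserve $\nu$. Under each of them the translates of a sheet are pairwise disjoint; for $H$ this uses the injectivity of $\alpha$. Hence they extend to commuting normal representations of $M$, $N$ and $N^{op}$.

Let $\Omega\subset Y$ correspond to the graph of $\alpha$, and put $T=1_\Omega$. Then $\|xT\|=\|x\|_2$ for $x\in M$. Directly from the definitions,
$$\sum_{g\in G}\int|\xi|\,|g\eta|\le m(\xi^\sharp\eta^\sharp)\le[\xi][\eta]\qquad(\xi,\eta\in\mathcal D).\tag{2.1}$$

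### Objects attached to the left action

We use standard facts about modules over a tracial von Neumann algebra [AP, Chapter 8]. Let $\mathcal N$ be the commutant of the left action of $N$, with its canonical semifinite trace $\operatorname{Tr}$.

For $\eta\in\mathcal H$ define $d_\eta\in L^1(N)_+$ by $\tau(ad_\eta)=\langle a\eta,\eta\rangle$. Call $\eta$ *left-bounded* if $V_\eta:\delta_g\mapsto g\eta$ is bounded from $\ell^2(G)$ to $\mathcal H$. Then $R_\eta=V_\eta V_\eta^*\in\mathcal N$ satisfies
$$\operatorname{Tr}(xR_\eta)=\langle x\eta,\eta\rangle,\qquad R_{x\eta}=xR_\eta x^*\qquad(x\in\mathcal N),$$
and
$$\operatorname{Tr}\big((R_\eta-1)_+\big)=\tau\big((d_\eta-1)_+\big).\tag{2.2}$$
We have $\|V_\eta\|\le[\eta]$ for $\eta\in\mathcal D$, and $\|V_u\|=\|u\|$ for $u\in L^2(\Omega)$.

Let $L=H\times G$, with $G$ acting on the left, and let $\mathcal C\subset\mathcal N$ be the commutant of $L$. Let $P$ be the supremum of the projections of $\mathcal C$ of finite trace. It is central in $\mathcal C$. Put $\mathcal K=P\mathcal H$.

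The $M$-central vectors of $L^2(\mathcal N,\operatorname{Tr})$ form the space $L^2(P\mathcal C,\operatorname{Tr})$. Let $D_\eta$ be the orthogonal projection of $R_\eta$ onto it. Then $D_\eta$ lies in the closed convex hull of the operators $hR_\eta h^{-1}$, $h\in H$, so it is bounded and positive. Moreover
$$\operatorname{Tr}(xD_\eta)=\langle x\eta,\eta\rangle\quad(x\in P\mathcal C),\qquad D_{y\eta}=yD_\eta y^*\quad(y\in\mathcal C).\tag{2.3}$$
In particular $D_\eta=0$ when $P\eta=0$.

Primes denote the corresponding objects for the right action of $G$: thus $d'_\eta,R'_\eta,P',\mathcal K'$, and so on. They never denote commutants. Replacing $G$ by its opposite group preserves the $L^1$ norm, so every statement below has a mirror image.

The right action lies in $\mathcal C$, so it commutes with $P$. Likewise $P'\in\mathcal C$. Thus $P$ and $P'$ commute with each other and with all three actions.

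## 3. Four structural lemmas

This section does not use Fourier-boundedness.

Call $\mathcal S\subset\mathcal H$ *tame* if for every $\varepsilon>0$ there are a finite $F\subset\mathcal D$ and an integer $r$ such that each element of $\mathcal S$ is within $\varepsilon$ of a sum of at most $r$ elements of $GF$. Sums of tame sets are tame. So is any set that can be uniformly approximated by tame sets.

**Lemma 3.1.** *(a) $\xi\in\mathcal K$ if and only if $H\xi$ is tame.*

*(b) If $\xi\in\mathcal K$ and $\psi:\mathbb C\to\mathbb C$ is Lipschitz with $\psi(0)=0$, then $\psi\circ\xi\in\mathcal K$.*

*(c) $P$ preserves positivity, and $0\le\xi\le1$ implies $0\le P\xi\le1$.*

*Proof.* (a) The vectors with tame orbit form a closed subspace. We show that it contains $e\eta$ whenever $\eta\in\mathcal D$ and $e\in\mathcal C$ is a projection of finite trace.

The operators $V_\xi V_\zeta^*$, with $\xi,\zeta\in\mathcal D$, span a dense subspace of $L^2(\mathcal N)$, because their closed span is an $\mathcal N$-bimodule of full support. Also $he\eta=eh\eta$, and $\|Xh\eta\|\le[\eta]\|X\|_2$ for $X\in\mathcal N$. So it suffices to show that the vectors
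$$V_\xi V_\zeta^*h\eta=\sum_g\langle h\eta,g\zeta\rangle\,g\xi\qquad(h\in H)$$
form a tame set. By (2.1) the coefficients have $\ell^1$ norm at most $[\eta][\zeta]$. Round their real and imaginary parts towards zero to multiples of $\delta$. The error has $\ell^2$ norm $O(\sqrt\delta)$. The rounded vector is a sum of $O(1/\delta)$ translates of $\pm\delta\xi$ and $\pm i\delta\xi$. This proves tameness.

Conversely, let $H\xi$ be tame and let $\zeta\in(1-P)\mathcal D$. Given $\varepsilon$, take $F$ and $r$ for $H\xi$. Since $D_\zeta=0$, the quantity
$$\sum_{\eta\in F}\sum_g|\langle h\zeta,g\eta\rangle|^2=\sum_{\eta\in F}\operatorname{Tr}(hR_\zeta h^{-1}R_\eta)$$
has infimum $0$ over $h\in H$. As $\langle\zeta,\xi\rangle=\langle h\zeta,h\xi\rangle$, we get $|\langle\zeta,\xi\rangle|\le\varepsilon\|\zeta\|$. Hence $\xi\in\mathcal K$.

(b) Fix $\eta_1,\dots,\eta_k\in\mathcal D$. By (2.1), the product $(g_1\eta_1)\cdots(g_k\eta_k)$ has norm less than $\varepsilon$ unless all $g_1^{-1}g_i$ lie in a finite set depending on $\varepsilon$. So these products form a tame set.

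Sums $\zeta$ of at most $r$ elements of $GF$ take values in a fixed finite set. On that set $\psi$ agrees with a polynomial without constant term. Hence the functions $\psi\circ\zeta$ form a tame set. Since $\psi$ is Lipschitz, $H(\psi\circ\xi)$ is tame.

(c) Suppose $\xi$ takes values in $I$, where $I=[0,\infty)$ or $[0,1]$. Let $\psi$ be the nearest-point retraction onto $I$. Then $\psi\circ P\xi$ lies in $\mathcal K$ and is at least as close to $\xi$ as $P\xi$ is. So it equals $P\xi$. ∎

By (b) and dominated convergence, the sets whose indicators lie in $\mathcal K$ are closed under differences and countable intersections. For real $\xi\in\mathcal K$ they include $\{\xi=c\}$ when $c\ne0$, and $\{\xi>0\}$ when this set has finite measure.

**Lemma 3.2.** *If $u\in L^2(\Omega)$, then $\|D_u\|\le\|u\|_{L^1}^2$.*

*Proof.* By continuity we may assume $u\in\mathcal D$. For $v\in\mathcal D$, Cauchy–Schwarz and (2.1) give
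$$\operatorname{Tr}(hR_uh^{-1}R_v)=\sum_g|\langle v,ghu\rangle|^2\le\|u\|_{L^1}\;m\big((|v|^2)^\sharp\cdot hu^\sharp\big).$$
Apply the mean ergodic theorem in $L^2(\mathcal N)\oplus L^2(m)$. Since $m$ is ergodic, convex combinations of the pairs $(hR_uh^{-1},hu^\sharp)$ converge to $(D_u,\|u\|_{L^1})$. Thus $\langle D_uv,v\rangle\le\|u\|_{L^1}^2\|v\|^2$. ∎

The next lemma is an uncertainty principle for two mutually unbiased bases.

**Lemma 3.3.** *$(1-z)PP'=0$.*

*Proof.* Let $e\in\mathcal C$ and $e'\in\mathcal C'$ be projections of finite trace. Let $\xi\in(1-z)e\mathcal H$ and $\eta\in(1-z)e'\mathcal H$. We show that $\xi\perp\eta$.

Choose a unital copy of $M_n(\mathbb C)$ in $(1-z)M$. Let $(p_i)$ and $(q_k)$ be the minimal projections of the standard basis and the Fourier basis, so that $\|p_iq_k\|=n^{-1/2}$.

Let $a_i\in N$ be the support of $d_{p_i\xi}$. Then $a_ip_i\xi=p_i\xi$, and $\tau(a_i)$ is the trace of the projection onto $\overline{Np_i\xi}\subset p_ie\mathcal H$. So $\sum\tau(a_i)\le\operatorname{Tr}e$. Likewise there are projections $b_k\in N$, acting on the right, that fix $q_k\eta$ and satisfy $\sum\tau(b_k)\le\operatorname{Tr}'e'$.

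The projections $\Pi=\sum p_ia_i$ and $\Pi'=\sum q_kb_k$ fix $\xi$ and $\eta$ respectively. For $\xi_0,\eta_0\in\mathcal D$,
$$\begin{aligned}|\langle\Pi\xi_0,\Pi'\eta_0\rangle|&=\Big|\sum_{i,k}\langle p_ib_k\xi_0,q_ka_i\eta_0\rangle\Big|\\&\le n^{-1/2}\Big(\sum_k\|b_k\xi_0\|^2\Big)^{1/2}\Big(\sum_i\|a_i\eta_0\|^2\Big)^{1/2}\\&\le n^{-1/2}[\xi_0][\eta_0]\,(\operatorname{Tr}e\,\operatorname{Tr}'e')^{1/2}.\end{aligned}$$
Choose $\xi_0,\eta_0$ close to $\xi,\eta$, and then let $n\to\infty$. ∎

The last lemma is a form of Popa's local quantization principle [Po]. We include a proof because our algebras need not be factors.

**Lemma 3.4.** *Let $\mathcal M$ be of type II$_1$, and let $\zeta$ be a vector in a Hilbert $\mathcal M$-bimodule that is orthogonal to all central vectors. Then $\inf\|\sum p_i\zeta p_i\|=0$, where the infimum is over finite partitions of $1$ into projections of $\mathcal M$.*

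*Proof.* For a subalgebra $B$, let $E_B$ be the projection onto the $B$-central vectors. Let $\delta$ be the supremum of $\|\zeta-E_B\zeta\|$ over unital copies $B$ of $M_2(\mathbb C)$.

A symmetry $s=2p-1$ with $p\sim1-p$ lies in such a copy, so $\|s\zeta-\zeta s\|\le2\delta$. Every symmetry is a product of two of these, as one sees by halving both of its spectral projections. Self-adjoint contractions lie in the closed convex hull of the symmetries. Therefore $\|u\zeta-\zeta u\|\le8\delta$ for every unitary $u$. Since $0$ lies in the closed convex hull of the vectors $u\zeta u^*$, we get $\|\zeta\|\le8\delta$. So some $B$ satisfies $\|E_B\zeta\|^2\le\frac{80}{81}\|\zeta\|^2$.

Repeat the argument with the vector $E_B\zeta$ and the relative commutant of $B$, acting on the $B$-central vectors. This produces unital copies $B$ of $M_n(\mathbb C)$ with $n$ arbitrarily large and $\|E_B\zeta\|$ arbitrarily small.

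Now let $(p_i)$ be the minimal projections of a Haar-random orthonormal basis of $\mathbb C^n$. Every $B$-bimodule is a multiple of $M_n(\mathbb C)$. Schur's lemma on the traceless matrices then gives
$$\mathbb E\Big\|\sum p_i\zeta p_i\Big\|^2=\|E_B\zeta\|^2+\frac{\|\zeta-E_B\zeta\|^2}{n+1}.\qquad∎$$

## 4. Using boundedness

For $\eta\in\mathcal H$ put $w(\eta)=\tau((d_\eta-1)_+)$ and $w'(\eta)=\tau((d'_\eta-1)_+)$. Since $w(\eta)=\sup_{0\le a\le1}(\langle a\eta,\eta\rangle-\tau(a))$, we have
$$|w(\eta)-w(\eta_0)|\le\|\eta-\eta_0\|\,(\|\eta\|+\|\eta_0\|),\tag{4.1}$$
and likewise for $w'$.

**Lemma 4.1.** *There is a constant $c$ such that for all $x\in M$ and $\eta\in\mathcal H$,*
$$|\langle xT,\eta\rangle|\le c\|x\|_1+2\|x\|_2\big(w(\eta)+w'(\eta)\big)^{1/2}.$$
*If $x\in zM$, the term $w'(\eta)$ can be omitted.*

*Proof.* By continuity assume $x\in\mathbb C[H]$ and $\eta\in\mathcal D$. This also covers the second assertion, since $z\in\mathbb C[H]$. Regard elements of $\mathcal D$ as functions $\eta(b)=\sum_g\eta(b,g)\lambda_g\in N$. Then $(xT)(b)=\alpha_*(\check x\lambda_b)$, where $x\mapsto\check x$ is the trace-preserving anti-automorphism $\lambda_h\mapsto\lambda_{h^{-1}}$.

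Define $S:N\to M$ by $\tau(S(y)^*a)=\tau(y^*\alpha_*a)$. Then $\|S\|\le C$. Let $\mathbb E$ denote expectation over $b$ for a finitely supported probability $\mu$ on $H$. For any function $\zeta:H\to N$,
$$\big|\mathbb E\,\tau(\zeta^*\cdot xT)\big|=\big|\tau\big(\check x\,\mathbb E\,\lambda_bS(\zeta(b))^*\big)\big|\le\|x\|_1\,\|\mathbb E\,S(\zeta)S(\zeta)^*\|^{1/2}.\tag{4.2}$$
Applying (G) to the maps $y\mapsto S(y^*)^*v$, for unit vectors $v$, gives
$$\|\mathbb E\,S(\zeta)S(\zeta)^*\|\le C^2\big(\|\mathbb E\,\zeta\zeta^*\|+\|\mathbb E\,\zeta^*\zeta\|\big).\tag{4.3}$$

Put $d=\mathbb E\,\eta\eta^*$ and $d'=\mathbb E\,\eta^*\eta$. Let $q,q'$ be their spectral projections for $[0,2]$, and take $\zeta=q\eta q'$. Then (4.2) is at most $2C\|x\|_1$. Also
$$\mathbb E\|\eta-\zeta\|_2^2\le\tau(d(1-q))+\tau(d'(1-q'))\le2\tau((d-1)_+)+2\tau((d'-1)_+).$$
Since $\|(xT)(b)\|_2=\|x\|_2$, this proves the inequality with $\mu$ in place of $m$.

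If $x\in zM$, replace $S$ by $zS$ in (4.2). The irreducible representations of $zM$ have dimension at most some $n_0$. Every functional $\varphi$ on $N$ satisfies $\mathbb E|\varphi(\zeta)|^2\le\|\varphi\|^2\|\mathbb E\,\zeta\zeta^*\|$. Summing over matrix entries, we may replace the right side of (4.3) by $n_0^2C^2\|\mathbb E\,\zeta\zeta^*\|$. Now take $\zeta=q\eta$.

It remains to pass from $\mu$ to $m$. As $\mu$ varies, the triples $(d,d',\mathbb E\,\tau(\eta^*\cdot xT))$ form a bounded convex subset of $L^2(N)\oplus L^2(N)\oplus\mathbb C$. Each coordinate in the standard basis is the $\mu$-integral of a $\mathfrak B$-simple function. The mean $m$ is a pointwise limit on $\mathfrak B$ of such $\mu$. So $(d_\eta,d'_\eta,\langle xT,\eta\rangle)$ lies in the weak closure of this convex set, hence in its norm closure. The inequality passes to norm limits. ∎

**Lemma 4.2.** *There is a constant $c_1$ such that $|\langle T,\eta\rangle|\le c_1\|D_\eta\|^{1/2}$ for every left-bounded $\eta$ that lies in $z\mathcal H$ or in $(1-z)(1-P')\mathcal H$.*

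*Proof.* By scaling, it suffices to show that $D_\eta\le1/(2|\mathcal U|)$ implies $|\langle T,\eta\rangle|\le c$.

Let $(p_i)$ be a finite partition of $z$, or of $1-z$, into projections of $M$. Put $Q(X)=\sum p_iXp_i$. Apply Lemma 4.1 to $p_i$ and $p_i\eta$, sum over $i$, and use Cauchy–Schwarz:
$$|\langle T,\eta\rangle|\le c+2\Big(\sum w(p_i\eta)+\sum w'(p_i\eta)\Big)^{1/2}.\tag{4.4}$$
The second sum is absent when $\eta\in z\mathcal H$. We show that the sums can be made arbitrarily small.

By (2.2), $\sum w(p_i\eta)=\operatorname{Tr}((QR_\eta-1)_+)$. For self-adjoint $X,X_0\in L^2(\mathcal N)$ with $X_0\le\frac12$, we have
$$\operatorname{Tr}((X-1)_+)\le\|X-X_0\|_2^2.\tag{4.5}$$
Indeed, if $t$ is the trace of $1_{(1,\infty)}(X)$, the left side is at most $\sqrt t\,\|X-X_0\|_2-t/2$.

Suppose $\eta\in z\mathcal H$. Along finer and finer central partitions of $z$, the operators $QR_\eta$ converge in $L^2$ to some $X_0\ge0$ that commutes with the centre of $zM$. The average of the $\mathcal U$-conjugates of $X_0$ is $M$-central and has the same inner products with central vectors as $R_\eta$. So it equals $D_\eta$. Hence $X_0\le|\mathcal U|D_\eta\le\frac12$, and (4.5) makes the first sum small.

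Suppose $\eta\in(1-z)(1-P')\mathcal H$. Choose $\eta_0\in(1-z)(1-P')\mathcal D$ close to $\eta$. It is right-bounded, and $D'_{\eta_0}=0$. So $(R_\eta-D_\eta)\oplus R'_{\eta_0}$ is orthogonal to all central vectors. Since $QD_\eta=D_\eta$, Lemma 3.4 for $(1-z)M$ gives one partition for which both $\|QR_\eta-D_\eta\|_2$ and $\|QR'_{\eta_0}\|_2$ are small. By (4.5), both $\sum w(p_i\eta)$ and $\sum w'(p_i\eta_0)$ are small. Finally, (4.1) and Cauchy–Schwarz give
$$\sum w'(p_i\eta)\le\sum w'(p_i\eta_0)+\|\eta-\eta_0\|(\|\eta\|+\|\eta_0\|).\qquad∎$$

**Proposition 4.3.** *We have $zT\in\mathcal K\cap\mathcal K'$ and $(1-P)(1-P')T=0$. With $c_2=2c_1$, every left-bounded $\eta$ satisfies*
$$|\langle PT,\eta\rangle|\le c_2\|D_\eta\|^{1/2}.\tag{4.6}$$

*Proof.* The vectors $\eta=z(1-P)T$ and $\eta=(1-z)(1-P)(1-P')T$ have $D_\eta=0$ and $\langle T,\eta\rangle=\|\eta\|^2$. By Lemma 4.2 they vanish. By symmetry $z(1-P')T=0$. For (4.6), apply Lemma 4.2 to $zP\eta$ and to $(1-z)P\eta$. The second vector lies in $(1-P')\mathcal H$ by Lemma 3.3. ∎

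## 5. Proof of Theorem 2.1

All identities between subsets of $Y$ are modulo null sets.

**Step 1: splitting the graph.** Put $f=PT$ and $A=\{f=1\}$. By Lemma 3.1, $0\le f\le1$ and $1_A\in\mathcal K$. Since $\langle T,1_A\rangle=\langle f,1_A\rangle=\nu(A)$, we have $A\subset\Omega$.

Let $A_1=\Omega\setminus A$. By Proposition 4.3, $T-f\in\mathcal K'$. As $A_1=\{T-f>0\}$, we get $1_{A_1}\in\mathcal K'$. Therefore $P'T\ge P'1_{A_1}=1_{A_1}$, and
$$\Omega=A\cup A',\qquad\text{where }A'=\{P'T=1\}.\tag{5.1}$$

By Lemma 3.3, $(1-z)P1_{A_1}=0$. Also $z1_{A_1}=zT-z1_A\in\mathcal K$. Hence $f=1_A+z1_{A_1}$. By (K), *the values of $f$ lie in $|Z|^{-1}\mathbb Z$.*

**Step 2: a Hilbert space factorization.** Let $D=D_f$ and $e_\delta=1_{[\delta,\infty)}(D)$. The vector $\eta=D^{-1/2}e_\delta f$ is left-bounded. By (2.3) it satisfies $D_\eta=e_\delta$ and $\langle f,\eta\rangle=\operatorname{Tr}(e_\delta D^{1/2})$. So (4.6) gives
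$$\operatorname{Tr}D^{1/2}\le c_2.$$
By (2.3) again, the limit $a=\lim_{\delta\to0}D^{-1/4}e_\delta f$ exists in $\mathcal H$, and $D^{1/4}a=f$.

For $u\in L^2(\Omega)$, Lemma 3.2 gives
$$\|D^{1/4}u\|^2=\operatorname{Tr}(D^{1/2}D_u)\le c_2\|u\|_{L^1}^2.$$
So $D^{1/4}$ extends to a bounded operator $L^1(\Omega)\to\mathcal H$. Hilbert spaces have the Radon–Nikodym property. Hence $D^{1/4}u=\int_\Omega u\,\kappa\,d\nu$ for a bounded, measurable, separably valued $\kappa:\Omega\to\mathcal H$. Since $D$ commutes with $L$, for each $\ell\in L$ we obtain
$$(\ell f)(y)=\langle\kappa(y),\ell a\rangle\quad\text{for almost every }y\in\Omega.\tag{5.2}$$

**Step 3: cells.** Partition $A$ into countably many non-null sets on each of which $\|\kappa(y)-\kappa(y')\|\,\|a\|<1/|Z|$. By (5.2) and Step 1, every $\ell f$ is constant on each of these sets. Merge two sets when all the constants agree, and call the resulting sets *cells*.

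There are countably many cells, so each cell is the intersection of $A$ with countably many level sets of functions $\ell f$. This has two consequences. First, $1_B\in\mathcal K$ for every cell $B$. Second, every $\ell f$ is constant on every translate of a cell, so two translates of cells are either equal or disjoint.

There are in fact only finitely many cells. Cells in one $L$-orbit have the same positive measure and lie in $\Omega$, so each orbit contains finitely many. Suppose $B_1,\dots,B_n$ lie in distinct orbits, and put $u_j=1_{B_j}/\nu(B_j)$. The $u_j$ generate mutually orthogonal $L$-invariant subspaces, so the $D_{u_j}$ have orthogonal supports. By Lemma 3.2,
$$D_{\sum u_j}\le n\sum D_{u_j}\le n.$$
Now (4.6) gives $n=\langle f,\sum u_j\rangle\le c_2\sqrt n$. So there are at most $c_2^2$ orbits.

**Step 4: homomorphisms.** Fix a cell $B$. By Lemma 3.1(a), $H1_B$ is tame. Take $F$ and $r$ for $\varepsilon=\|1_B\|/2$. Then for each $h\in H$ there are $g\in G$ and $\eta\in F$ with
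$$|\langle g^{-1}h1_B,\eta\rangle|\ge\nu(B)/(2r).$$
Distinct translates of $1_B$ are orthogonal. By Bessel's inequality only finitely many of them satisfy such a bound. So the sets $hB$ fall into finitely many $G$-orbits, and
$$H_B=\{h\in H:(h,g)B=B\text{ for some }g\in G\}$$
is a subgroup of finite index.

The $G$-translates of $\Omega$ are disjoint, so the element $g=\rho_B(h)$ is unique, and $\rho_B$ is a homomorphism. It is injective because the $H$-translates of $\Omega$ are disjoint. For $h\in H_B$ we have
$$B\subset\Omega\cap(h,\rho_B(h))^{-1}\Omega.$$
The right side corresponds to the part of the graph of $\alpha$ lying over $\{b:\alpha(hb)=\rho_B(h)\alpha(b)\}$.

The mirror argument partitions $A'$ into finitely many cells and yields anti-homomorphisms. Let $H_*$ be the intersection of the finitely many subgroups obtained. By (5.1), the cells together cover $\Omega$. This proves Theorem 2.1. ∎

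## 6. Proofs of Theorems A and B

### Theorem B

The map $\alpha$ is Fourier-bounded, because $\alpha_*=\Phi^{-1}$. So is its restriction to any subgroup. On an amenable subgroup, apply Theorem 2.1 with $\mathfrak B$ the algebra of all subsets. At least one injective homomorphism or anti-homomorphism results, and either gives an embedding.

Now let $\Phi$ and $\Phi^{-1}$ be completely bounded. Let $\mathfrak B$ consist of the sets whose indicators are weakly almost periodic. It carries an invariant mean, hence an ergodic one. We must check that $E=E(s,t,g,k)$ belongs to $\mathfrak B$.

The set $E$ is the fixed-point set of $\theta(b)=s^{-1}\alpha^{-1}(g\alpha(tb)k)$. The map $\lambda_b\mapsto\lambda_{\theta(b)}$ is completely bounded on $VN(H)$. So it has the form $V^*\pi(\cdot)W$ for a representation $\pi$ and bounded operators $V,W$. Then
$$1_E(ab)=\langle\lambda_{\theta(ab)}\delta_{b^{-1}},\delta_a\rangle=\langle\pi(\lambda_b)W\delta_{b^{-1}},\pi(\lambda_a)^*V\delta_a\rangle.$$
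By Grothendieck's double limit criterion, $1_E$ is weakly almost periodic. Theorem 2.1 applies. ∎

### Theorem A

Now $G$ and $H$ are locally compact. After translating, it suffices to assume $\alpha(e)=e$ and to find an open subgroup on which $\alpha$ is a homomorphism or an anti-homomorphism. A subscript $d$ denotes the discrete topology.

**Lemma 6.1.** *The map $\alpha:H_d\to G_d$ is Fourier-bounded.*

*Proof.* Let $v=\langle\lambda_{H_d}(\cdot)\xi,\eta\rangle$ with $\xi,\eta$ finitely supported. For a small compact neighbourhood $U$ of $e$, put $\xi_U=|U|^{-1/2}\sum_s\xi(s)1_{sU}$, and define $\eta_U$ likewise. The functions $v_U=\langle\lambda_H(\cdot)\xi_U,\eta_U\rangle$ have $A(H)$ norm at most $\|\xi\|\|\eta\|$. They tend pointwise to $v$ as $U$ shrinks.

Balls in $B(G_d)$ are closed under pointwise limits. So $v\circ\alpha^{-1}$ has $B(G_d)$ norm at most $\|\Phi^{-1}\|\|\xi\|\|\eta\|$. It is finitely supported, so this is also its $A(G_d)$ norm. The lemma follows by density. ∎

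**Lemma 6.2.** *For every continuous homomorphism $\gamma:\mathbb R\to H$ and every $b\in H$, the map $\varphi(t)=\alpha(\gamma(t)b)$ is affine.*

*Proof.* Let $W=\gamma(\mathbb R)$. By Lemma 6.1, pushing forward along $w\mapsto\alpha(wb)$ is a bounded homomorphism $A(W_d)\to B(G_d)$. Since $W$ is abelian, Host's theorem [Ho] shows that it comes from a piecewise affine map. A map of discrete groups is piecewise affine exactly when its graph lies in the coset ring ([IS, Lemma 1.2], [Da, Section 2]). Pulling the graph back by $\gamma$, we see that $\varphi:\mathbb R_d\to G_d$ is piecewise affine.

Proper subgroups of $\mathbb R$ have infinite index, so finitely many of their cosets cannot cover $\mathbb R$ [Ne]. Hence $\varphi$ agrees with one affine map outside a finite union $X$ of cosets of proper subgroups.

Such a union has empty interior. Otherwise $X+\delta\mathbb Z=\mathbb R$ for some $\delta>0$, and so $U+\delta\mathbb Z=\mathbb R$ for some proper subgroup $U$. Then $\mathbb R/U$ would be nontrivial, cyclic and divisible, which is impossible.

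For fixed $s$, the element $\varphi(t+s)\varphi(t)^{-1}$ is constant for $t\notin X\cup(X-s)$. By continuity it is constant for all $t$. ∎

Call a continuous map $\varphi$ from a connected Lie group to a topological group *geodesic* if every map $t\mapsto\varphi(\exp(tX)x)$ is affine. This property is preserved by translations and by pointwise inversion.

**Lemma 6.3.** *A geodesic map into a Lie group is analytic, and is determined by its value and differential at $e$. Two geodesic maps into $G$ are either equal or agree only on a Haar-null set.*

*Proof.* Suppose the target is a Lie group and $\varphi(e)=e$. Then $\varphi(\exp tX)=\exp(t\dot\varphi X)$ for a homogeneous map $\dot\varphi$ of the Lie algebras.

For $x,y$ near $e$, write $xy=\exp X$. The points $y^{-1}$, $x$, $xyx$ are $\exp(tX)y^{-1}$ for $t=0,1,2$. Hence $\varphi(xyx)=\varphi(x)\varphi(y)\varphi(x)$. The formula
$$\exp t(X+Y)=\lim_n\big(e^{tX/2n}e^{tY/n}e^{tX/2n}\big)^n$$
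now shows that $\dot\varphi$ is additive, hence linear. So $\varphi$ is analytic near $e$, and by translation everywhere. This proves the first claim.

If two geodesic maps into $G$ agree at a point, translate so that both send $e$ to $e$. They then take values in the identity component $G_0$. By the Gleason–Yamabe theorem, continuous homomorphisms to Lie groups separate the points of $G_0$. The second claim follows from analyticity. ∎

By the Iwasawa–Gluškov local splitting theorem (see [HK]), there is a continuous open homomorphism $q:K\times\Lambda\to H$, with $K$ compact and $\Lambda$ a simply connected Lie group. Put $\beta=\alpha\circ q$. By Lemma 6.2, the map $x\mapsto\alpha(hq(k,x))$ is geodesic for all $h\in H$ and $k\in K$.

**Lemma 6.4.** *Let $\Sigma$ be an amenable connected Lie subgroup of $\Lambda$. Then $\beta$ is a homomorphism or an anti-homomorphism on $K_1\times\Sigma$, for some open subgroup $K_1\le K$.*

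*Proof.* Let $S=q(K\times\Sigma)$, regarded as a discrete group. Let $\mathfrak B$ consist of the subsets of $S$ with Borel preimage in $K\times\Sigma$. The sets $E(s,t,g,k)$ for $\alpha|_S$ have closed preimages, so they belong to $\mathfrak B$.

Since $K\times\Sigma$ is amenable, there are invariant means on $\mathfrak B$ that vanish on all sets with null preimage. They form a closed face of the set of invariant means. So one of them, $m$, is ergodic. Apply Theorem 2.1 to $\alpha|_S$, obtaining a finite-index subgroup $S_*$ and maps $\rho_i,\sigma_j$.

Fix a finite $F\subset S_*$. Let $E\subset K\times\Sigma$ be the preimage of the union in Theorem 2.1. It is closed. By Lemma 6.3, each slice $\{k\}\times\Sigma$ either lies in $E$ or meets $E$ in a null set.

The set of $k$ of the second kind is open. If it were nonempty, finitely many of its translates would cover $K$. By Fubini's theorem, the corresponding translates of $E$ would have null intersection. But this intersection is the preimage of a set of mean $1$. Hence $E=K\times\Sigma$.

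Taking $b=e$, we see that $\alpha$ agrees on $F$ with some $\rho_i$ or $\sigma_j$. There are finitely many of these maps and $F$ is arbitrary, so $\alpha$ agrees with one of them on all of $S_*$. The preimage of $S_*$ has finite index in $K\times\Sigma$. Its closure is therefore an open subgroup, necessarily of the form $K_1\times\Sigma$. Conclude by continuity. ∎

Let $\mathfrak l$ be the Lie algebra of $\Lambda$, and let $\mathfrak r$ be its radical. Let $\mathfrak p$ be the preimage in $\mathfrak l$ of a minimal parabolic subalgebra of $\mathfrak l/\mathfrak r$. For $x\in\Lambda$, let $\Sigma_x$ be the connected Lie subgroup with Lie algebra $\mathfrak p_x=\operatorname{Ad}(x)\mathfrak p$. It is amenable, because $\mathfrak p$ has compact Levi factor.

**Lemma 6.5.** *The spaces $\mathfrak p_x$ span $\mathfrak l$, and the spaces $\wedge^2\mathfrak p_x$ span $\wedge^2\mathfrak l$.*

*Proof.* The first span is an ideal containing $\mathfrak p$, so it is $\mathfrak l$. The second span therefore contains $\mathfrak r\wedge\mathfrak l$, and we may assume that $\mathfrak l$ is semisimple.

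The complexification of the second span is an $\mathfrak l_{\mathbb C}$-submodule. It contains $\wedge^2\mathfrak b$ for one Borel subalgebra $\mathfrak b$, hence for all of them. Any two elements of a Chevalley basis lie in a common Borel subalgebra, except for the pairs $e_\theta,e_{-\theta}$. For these pairs, use $\operatorname{ad}(e_{-\theta})(h_\theta\wedge e_\theta)=2\,e_{-\theta}\wedge e_\theta$. ∎

*Proof of Theorem A.* Let $\Lambda_+$ be the set of $x$ for which Lemma 6.4 gives a homomorphism for $\Sigma_x$. Let $\Lambda_-$ be the set of $x$ for which it gives an anti-homomorphism. Since $\Lambda=\Lambda_+\cup\Lambda_-$, one of these sets is not contained in the zero set of any nonzero analytic function. Replacing $\alpha$ by $\alpha(\cdot)^{-1}$ if necessary, we may assume it is $\Lambda_+$.

Then both spans in Lemma 6.5 are attained by finitely many $x_1,\dots,x_n\in\Lambda_+$. Choose an open subgroup $K_1\le K$ such that $\beta$ is a homomorphism on each $K_1\times\Sigma_{x_i}$.

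Let $\varphi=\beta(e,\cdot)$, and let $\pi$ be a continuous homomorphism from $G_0$ to a Lie group. The differential of $\pi\varphi$ preserves brackets on each $\mathfrak p_{x_i}$, hence on $\mathfrak l$. It integrates to a homomorphism on $\Lambda$, which equals $\pi\varphi$ by Lemma 6.3. Such maps $\pi$ separate points, so $\varphi$ is a homomorphism.

For $k\in K_1$, consider the geodesic maps
$$x\mapsto\beta(k,e)^{-1}\beta(k,x),\qquad x\mapsto\beta(k,x)\beta(k,e)^{-1}.$$
Both agree with $\varphi$ on each $\Sigma_{x_i}$. After composing with any $\pi$ they have the same differential as $\pi\varphi$, so both equal $\varphi$. Thus
$$\beta(k,x)=\beta(k,e)\varphi(x)=\varphi(x)\beta(k,e).$$
So $\beta$ is a homomorphism on $K_1\times\Lambda$, and $\alpha$ is a homomorphism on the open subgroup $q(K_1\times\Lambda)$. ∎

*Proof of the Corollary.* Part 1 holds because $\alpha$ is a homeomorphism and anti-isomorphic groups are isomorphic. For part 2, a connected group has no proper open subgroup. Translations, topological isomorphisms and inversion all induce isometries of Fourier algebras.

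For part 3, open cosets are unions of connected components, and the group of components is compact. So finitely many of the cosets from Theorem A cover $H$. Hence $\alpha$ is affine or anti-affine on each coset of one open normal subgroup of finite index. Conversely, every mixed piecewise affine homeomorphism on $H$ has this form. It splits $A(H)$ and $A(G)$ into finite direct sums of ideals supported on open cosets, and it matches the summands isometrically. ∎

## 7. Proof of Theorem C

### A counterexample to Spronk's conjecture

Let $Q$ be the group generated by the standard generators $e_i$, $i\in\mathbb Z$, of the infinite Clifford algebra. Writing $\epsilon$ for the central element $-1$, we have
$$e_i^2=\epsilon^2=1,\qquad e_ie_j=\epsilon e_je_i\quad(i\ne j).$$
Let $G=Q\rtimes\mathbb Z$, where $\mathbb Z$ shifts the indices. This group is solvable, and it is generated by $e_0$ and the shift. Let $\alpha$ exchange $e_i$ with $\epsilon e_i$ for every $i$, and fix all other elements of $G$.

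**The map $\alpha$ induces an automorphism.** Put $p=(1-\lambda_\epsilon)/2$. For a finite sum $X=\sum a_i\lambda_{e_i}p$, anticommutation gives $X^*X+XX^*=2\|a\|_2^2\,p$. So $\|X\|\le\sqrt2\|a\|_2$. By duality, every $u\in A(G)$ satisfies
$$\sum_i|u(e_i)-u(\epsilon e_i)|^2\le8\|u\|_{A(G)}^2.$$
The $A(G)$ norm is at most the $\ell^2$ norm, so $\|u\circ\alpha-u\|_{A(G)}\le4\|u\|_{A(G)}$. Thus $u\mapsto u\circ\alpha$ is an involutive automorphism of norm at most $5$.

**The map $\alpha$ is not mixed piecewise affine.** Suppose it is. Then $G$ is a finite union of sets $C\setminus(C_1\cup\dots\cup C_r)$, where $C$ and the $C_j$ are cosets, and on each such set $\alpha$ agrees with an affine or anti-affine map $\beta:C\to G$. One of these sets contains $e_i$ for all $i$ in an infinite set $I$.

For $i_1<\dots<i_5$ in $I$, the element
$$w=e_{i_1}e_{i_2}^{-1}e_{i_3}e_{i_4}^{-1}e_{i_5}$$
lies in $C$. Reversing the order of the five factors multiplies $w$ by $\epsilon^{10}=1$. So in both the affine and the anti-affine case, $\beta(w)=\epsilon^5w=\epsilon w$. But $\alpha(w)=w$. Hence $w$ lies in some $C_j$.

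By Ramsey's theorem, there is an infinite $I'\subset I$ such that all these products with indices in $I'$ lie in the same $C_j$. For distinct $i,k\in I'$, the subgroup $C_j^{-1}C_j$ then contains $e_ie_k$ or $\epsilon e_ie_k$. Taking commutators shows that it contains $\epsilon$, and hence every $e_ie_k$. Multiplying such a product $w$ by two of these elements shows that $C_j$ contains some $e_i$ with $i\in I'$. This contradicts the choice of $I$. ∎

### Free groups

We combine a variant of Leinert's free sets with Pełczyński's decomposition method. Write $\simeq$ for complete isomorphism of algebras.

**Lemma 7.1.** *If a discrete group $H$ contains the free product $W*\mathbb F_\infty$, then $A(H)\simeq A(H)\oplus A(W)$.*

*Proof.* Let $x_1,x_2,\dots$ be the free generators of $\mathbb F_\infty$, and put $E=\bigcup_ix_iW$. Form the bipartite graph on $H\sqcup H/W$ that joins $s$ to $sx_iW$ for every $i$. A cycle would give a relation
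$$x_{i_1}w_1x_{j_1}^{-1}\cdots x_{i_n}w_nx_{j_n}^{-1}=e,$$
where $j_k\ne i_{k+1}$, and for each $k$ either $w_k\ne e$ or $i_k\ne j_k$. No such relation holds in the free product. So the graph is a forest.

Root each tree, and assign each edge to its endpoint farther from the root. This writes the bipartite adjacency matrix as a sum of two $0$–$1$ matrices. One has at most one $1$ in each row, and the other has at most one $1$ in each column. Therefore $(s,t)\mapsto1_E(s^{-1}t)$ is a Schur multiplier of norm at most $2$. By [BF], multiplication by $1_E$ is completely bounded on $A(H)$.

Write $A_X$ for the ideal of functions in $A(H)$ supported in $X$. Then
$$A(H)\simeq A_{H\setminus E}\oplus A_E,\qquad A_E\simeq A_{E\setminus x_1W}\oplus A(W).$$
The injective endomorphism of $W*\mathbb F_\infty$ that fixes $W$ and sends $x_i$ to $x_{i+1}$ maps $E$ onto $E\setminus x_1W$. So $A_E\simeq A_{E\setminus x_1W}$, and the lemma follows. ∎

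Let $G$ and $H$ be countable nonabelian free groups. Both $G*\mathbb F_\infty$ and $H*\mathbb F_\infty$ are isomorphic to $\mathbb F_\infty$, which embeds in both $G$ and $H$. Applying Lemma 7.1 twice gives
$$A(H)\simeq A(H)\oplus A(G)\simeq A(G).$$
This completes the proof of Theorem C. ∎

## References

[AEK] M. Anoussis, G. K. Eleftherakis, A. Katavolos, *Homomorphisms of $L^1$ algebras and Fourier algebras*, arXiv:2302.09573.

[AP] C. Anantharaman, S. Popa, *An introduction to II$_1$ factors*, book manuscript.

[BF] M. Bożejko, G. Fendler, *Herz–Schur multipliers and completely bounded multipliers of the Fourier algebra of a locally compact group*, Boll. Un. Mat. Ital. A (6) 3 (1984).

[BH] A. Beurling, H. Helson, *Fourier–Stieltjes transforms with bounded powers*, Math. Scand. 1 (1953).

[Co] P. J. Cohen, *On homomorphisms of group algebras*, Amer. J. Math. 82 (1960).

[Da] M. Daws, *Completely bounded homomorphisms of the Fourier algebra revisited*, arXiv:2011.03962.

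[Ey] P. Eymard, *L'algèbre de Fourier d'un groupe localement compact*, Bull. Soc. Math. France 92 (1964).

[Fo] E. Formanek, *The type I part of the regular representation*, Canad. J. Math. 22 (1970).

[Ha] U. Haagerup, *The Grothendieck inequality for bilinear forms on C\*-algebras*, Adv. Math. 56 (1985).

[HK] K. H. Hofmann, L. Kramer, *Transitive actions of locally compact groups on locally contractible spaces*, arXiv:1301.5114.

[Ho] B. Host, *Le théorème des idempotents dans $B(G)$*, Bull. Soc. Math. France 114 (1986).

[IS] M. Ilie, N. Spronk, *Completely bounded homomorphisms of the Fourier algebras*, J. Funct. Anal. 225 (2005).

[Ka] E. Kaniuth, *Der Typ der regulären Darstellung diskreter Gruppen*, Math. Ann. 182 (1969).

[KR] Y. Kuznetsova, J. Roydor, *Homomorphisms with small bound between Fourier algebras*, arXiv:1706.00701.

[Ne] B. H. Neumann, *Groups covered by permutable subsets*, J. London Math. Soc. 29 (1954).

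[Ph] H. L. Pham, *Contractive homomorphisms of the Fourier algebras*, Bull. London Math. Soc. 42 (2010).

[Pi] G. Pisier, *Grothendieck's theorem for noncommutative C\*-algebras, with an appendix on Grothendieck's constants*, J. Funct. Anal. 29 (1978).

[Po] S. Popa, *Classification of amenable subfactors of type II*, Acta Math. 172 (1994), Appendix.

[Sp] N. Spronk, *Amenability properties of Fourier algebras and Fourier–Stieltjes algebras: a survey*, arXiv:1007.4804.

[Wa] M. E. Walter, *W\*-algebras and nonabelian harmonic analysis*, J. Funct. Anal. 11 (1972).
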